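\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\newcommand{\Real}{\mathbb R}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\Wo}{\mathring{W}}
\newcommand{\D}{\mathcal D}
\newcommand{\wa}{\mathfrak a}
\newcommand{\dn}{\downarrow}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{cor}{Corollary}

\begin{document}

\title{On monotonicity of higher order functionals \\ under rearrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $f$ be an integrable function on a space with a non-atomic measure of finite
total mass $V$. Its decreasing rearrangement $f^\dn$ is the non-increasing function
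on $(0,V)$ with the same distribution as $f$; the sign of $f$ is kept.
If $u$ is defined on a bounded open set $\Omega\subset\Real^n$, its symmetrization
is defined on the centred ball of measure $\abs\Omega$ by
$$\overline u(x):=\abs u^\dn(\omega_n\abs x^n),$$
where $\omega_n$ is the volume of the unit ball.
We call $u$ {\it symmetric decreasing} if $u=\overline u$.

Let $\mathfrak F$ be the set of convex non-decreasing functions
$F:[0,\infty)\to[0,\infty)$ with $F(0)=0$. For functions $f,h$ on two spaces of
the same mass we write
$$f\prec h\qquad\text{if}\qquad \int F(\abs f)\le\int F(\abs h)
\quad\text{for all }F\in\mathfrak F.$$
It suffices to check this for $F(\xi)=(\xi-t)_+$, $t>0$. Another equivalent condition is
$\int_0^s\abs f^\dn\le\int_0^s\abs h^\dn$ for all $s$. The relation $f\prec h$ implies
$\norm f\le\norm h$ for every rearrangement invariant norm,
see \cite[Chapter 2]{BS}.

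In this notation the P\'olya--Szeg\H o inequality reads
\begin{equation}
\label{PS}
\nabla\overline u\prec\nabla u,\qquad u\in\Wo_1^1(\Omega),
\end{equation}
see \cite{Kawohl}. Weighted versions of (\ref{PS}) were studied by Brock \cite{Br},
and recently in \cite{BCFM}. Bankevich and Nazarov \cite{BN} found all the weights
for which it holds on a segment, for symmetric and for monotone rearrangement.

All these results concern first derivatives. For higher derivatives (\ref{PS}) has
no literal analogue, since $\overline u$ may fail to have an integrable second
derivative even if $u$ is smooth; see \cite{Ci}. In most applications, however,
one only needs a symmetric competitor which is not smaller than $u$.
So we ask whether for a given $u$ there is a symmetric decreasing function $v$, on the
ball of the same measure and with the same boundary conditions, such that
\begin{eqnarray}
\label{toprove}
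\Delta v\prec\Delta u,&& u\prec v,\qquad\text{in the case } u\in\D(\Omega);\\
\label{toproveSegm}
v^{(m)}\prec u^{(m)},&& u\prec v,\qquad\text{in the case } u\in\Wo_1^m(-1,1).
\end{eqnarray}
Here $\D(\Omega)$ is the closure of $C_0^\infty(\Omega)$ in the norm
$\norm u_1+\norm{\Delta u}_1$. It contains $\Wo_p^2(\Omega)$ for $1\le p<\infty$,
and it corresponds to the boundary conditions of a clamped plate.

If only $u=0$ is required on $\partial\Omega$, then (\ref{toprove}) follows from
Talenti's comparison theorem \cite{T76}. For clamped {\it non-negative} functions it is
contained in \cite{T81}. The difficulty is that $u$ may change sign, and that $\abs u$
is then no longer admissible; see \cite{GGS} for the role of this obstacle in higher
order problems. It is the main difficulty in Rayleigh's conjecture, which
says that the disc minimizes $\norm{\Delta u}_2/\norm u_2$.
Talenti \cite{T81} reduced the conjecture to a problem on two balls, one for each sign of $u$.
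It was then proved by Nadirashvili \cite{Nad} for $n=2$, and by Ashbaugh and Benguria
\cite{AB} for $n=2,3$. The analogous question for the mean deflection of a plate was
settled in \cite{ABLL}. These papers deal with the $L_2$-norm of $\Delta u$ and with
one particular functional of $u$.

We prove that {\it in the plane $(\ref{toprove})$ holds for every $\Omega$ and every $u$}.
The function $v$ is given by an explicit formula, and $\abs{\Delta v}$ is even
equimeasurable with $\abs{\Delta u}$. Hence the disc is optimal for every pair of
rearrangement invariant norms of $\Delta u$ and $u$. In particular, Rayleigh's inequality
holds for all the quotients $\norm{\Delta u}_p/\norm u_q$.
The proof starts from Talenti's two discs. The new step is Lemma \ref{merge}, which merges
them into one disc for all integrands at once.
In dimensions $n\ge3$ we show that (\ref{toprove}) is false, even if $\Omega$ is a ball.

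As in \cite{BN}, we also determine the admissible weights. Let $\wa\in C^2(\Real^2)$ be
positive, and let $B$ be the centred disc of area $\int_\Omega\wa\,dx$.
We look for $v\in\D(B)$ such that for all $F\in\mathfrak F$
\begin{equation}
\label{toproveWeight}
\int\limits_B F(\abs{\Delta v})\,dx\le\int\limits_\Omega F\Big(\frac{\abs{\Delta u}}{\wa}\Big)\,\wa\,dx,
\qquad
\int\limits_\Omega F(\abs u)\,\wa\,dx\le\int\limits_B F(\abs v)\,dx .
\end{equation}
A radial $v$ with these properties exists for all $\Omega$ and $u$ if and only if $\log\wa$ is subharmonic.

On a segment we prove that {\it $(\ref{toproveSegm})$ holds for every order $m$}.
The survey \cite{NS} contains the conjecture that the extremal function in the embedding
$\Wo_p^m\to\Wo_q^k$ on a segment is symmetric whenever $k$ is even.
We obtain this for $k=0$, all $m$, $1<p<\infty$ and $1\le q\le\infty$.
Here we count sign changes, which is the tool used by Pinkus \cite{Pin} and by Buslaev and
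Tikhomirov \cite{BT} for problems with $q\le p$. We combine it with a reflection and with the
first integral of the Euler equation, and no relation between $p$ and $q$ is needed.
We do not settle the case $k>0$. Nor do we know whether the planar result extends to
orders higher than two.

There are eight sections. Section 2 contains the necessary conditions on the dimension and on
the weight. Section 3 is devoted to an inequality for concave functions of one variable.
The planar theorem is proved in Section 4, and its equality cases are described in Section 5.
Section 6 collects auxiliary statements on a segment, which lead to (\ref{toproveSegm}) in Section 7.
The extremals of one-dimensional embeddings are discussed in Section 8.

\section{Necessary conditions for (\ref{toprove}) and (\ref{toproveWeight})}

Functions from $\D(\Omega)$ are extended by zero to $\Real^n$. Note that $\int\Delta u\,dx=0$ for all of them.

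\begin{lm}
\label{radial}
Let $B\subset\Real^n$ be a centred ball, $n\ge2$, and let $\mathcal G$ be its Green function
for the Dirichlet Laplacian with pole at the origin. If $v\in\D(B)$ is radial, then
$\abs v\le\frac12\norm{\Delta v}_1\,\mathcal G$.
\end{lm}

\begin{proof}
The flux of $\nabla v$ through the sphere $\abs x=r$ equals
$\int_{\abs x<r}\Delta v=-\int_{\abs x>r}\Delta v$.
So its modulus is at most $\frac12\norm{\Delta v}_1$. The flux of $\nabla\mathcal G$ equals $-1$.
It remains to integrate along a radius, starting from $\partial B$.
\end{proof}

\begin{thm}
\label{necessary}
{\bf 1.} Let $n\ge3$, and let $B$ be the unit ball. There is $u\in C_0^\infty(B)$ such that
no radial $v\in\D(B)$ satisfies $(\ref{toprove})$. Moreover, there are $p,q\in(1,\infty)$ such that the
minimum of $\norm{\Delta u}_p/\norm u_q$ over $\Wo_p^2(B)$ is attained only by non-radial functions.

{\bf 2.} Let $n=2$. Suppose that for every bounded open $\Omega$ and every $u\in C_0^\infty(\Omega)$ there is a radial
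$v\in\D(B)$ satisfying $(\ref{toproveWeight})$ with $F(\xi)=\xi$. Then $\log\wa$ is subharmonic.
\end{thm}

\begin{proof}
{\bf 1.} We use a pair of opposite poles, as Fontana and Morpurgo \cite{FM} do for weak type estimates.
Let $N(x)=c_n\abs x^{2-n}$ be the fundamental solution of $-\Delta$, and put $q_*=\frac n{n-2}$.
Take $\eta\in C_0^\infty(B)$ equal to $1$ for $\abs x\le\frac12$, and for $0<\eps<\frac14$ set
$$w(x):=\eta(x)\big(N(x-\eps e_1)-N(x+\eps e_1)\big).$$
Then $\Delta w$ is a measure of total variation $M=2+O(\eps)$. We fix $\eps$ such that $M<2^{1+1/q_*}$.

Let $\theta<1$. For some $r\in(0,\eps)$ we have $\abs w\ge\theta N(\cdot\mp\eps e_1)$ in the balls of radius $r$
around $\pm\eps e_1$. Hence for $1<q<q_*$
$$\int\limits_B\abs w^q\,dx\ge2\,\theta^q\,r^{n-q(n-2)}\int\limits_B N^q\,dx .$$
Choosing $\theta$ close to $1$ and then $q$ close to $q_*$, we get $\norm w_q>\frac M2\norm N_{L_q(B)}$.
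A mollification of $w$ gives $u\in C_0^\infty(B)$ with
$$\norm u_q>\tfrac12\norm N_{L_q(B)}\norm{\Delta u}_1 .$$
On the other hand, Lemma \ref{radial} gives
$\norm v_q\le\frac12\norm N_{L_q(B)}\norm{\Delta v}_1$ for all radial $v\in\D(B)$.
This proves the first claim.

Next, $\norm{\Delta v}_1\le\abs B^{1-1/p}\norm{\Delta v}_p$, while $\norm{\Delta u}_p\to\norm{\Delta u}_1$ as $p\to1$.
So for $p>1$ close to $1$ the quotient of $u$ is less than that of any radial function.
The minimum is attained, since the embedding $\Wo_p^2(B)\to L_q(B)$ is compact.

{\bf 2.} In the plane $\int_B\mathcal G\,dx=\abs B/4\pi$. Thus the assumption and Lemma \ref{radial} yield
\begin{equation}
\label{L1}
\int\limits_\Omega\abs u\wa\,dx\le\frac1{8\pi}\int\limits_\Omega\wa\,dx\cdot\int\limits_\Omega\abs{\Delta u}\,dx,
\qquad u\in C_0^\infty(\Omega).
\end{equation}
Fix $x_0\in\Real^2=\mathbb C$, and put $\phi(z)=x_0+z+cz^2$ and $\mathfrak b=\wa(\phi)\abs{\phi'}^2$.
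We choose $c\in\mathbb C$ so that $\nabla\mathfrak b(0)=0$. Since $\log\abs{\phi'}$ is harmonic near $0$, we then have
$\Delta\mathfrak b(0)=\wa(x_0)\,\Delta\log\wa(x_0)$.

The integral $\int\abs{\Delta u}$ is conformally invariant. So for small $R$ the inequality (\ref{L1}) holds in the
disc $\abs z<R$ with $\mathfrak b$ in place of $\wa$.
We apply it to smooth radial functions for which the flux of $-\nabla u$ vanishes near $r=0$,
increases to $1$, and decreases to $0$ before $r=R$. They satisfy $\norm{\Delta u}_1=2$ and approximate
$\frac1{2\pi}\log\frac R{\abs z}$ in $L_1$. In the limit,
$$0\ge\int\limits_{\abs z<R}\Big(2\log\frac R{\abs z}-1\Big)\,\mathfrak b\,dz=-\frac{\pi R^4}{16}\,\Delta\mathfrak b(0)+o(R^4).$$
Therefore $\Delta\log\wa(x_0)\ge0$.
\end{proof}

\section{An inequality for concave functions}

Let $\Phi$ be a continuous concave function on $[0,V]$ with $\Phi(0)=\Phi(V)=0$.
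Its polarization with respect to the midpoint is
\begin{equation}
\label{H}
H(\sigma):=\left\{
\begin{aligned}
&\max\big(\Phi(\sigma),\Phi(V-\sigma)\big),&&0\le\sigma\le V/2,\\
&\min\big(\Phi(\sigma),\Phi(V-\sigma)\big),&&V/2\le\sigma\le V.
\end{aligned}
\right.
\end{equation}
We also put $k_s(\sigma):=\min(1,s/\sigma)$ for $s\ge0$, $\sigma>0$.

\begin{lm}
\label{merge}
{\bf 1.} The function $H$ is non-negative and absolutely continuous, $H(0)=H(V)=0$, and $\abs{H'}$ is
equimeasurable with $\abs{\Phi'}$.

{\bf 2.} If $a,b,s_1,s_2\ge0$ and $a+b\le V$, then
\begin{equation}
\label{mergeIneq}
\int\limits_0^a k_{s_1}(\sigma)\Phi(\sigma)\,d\sigma+\int\limits_0^b k_{s_2}(\sigma)\Phi(V-\sigma)\,d\sigma
\le\int\limits_0^V k_{s_1+s_2}(\sigma)H(\sigma)\,d\sigma .
\end{equation}
\end{lm}

\begin{proof}
{\bf 1.} The derivatives of two absolutely continuous functions agree almost everywhere on the set where the
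functions coincide. Hence for almost all $\sigma$ the pair $\abs{H'(\sigma)}$, $\abs{H'(V-\sigma)}$ is a permutation
of the pair $\abs{\Phi'(\sigma)}$, $\abs{\Phi'(V-\sigma)}$. The other assertions are immediate.

{\bf 2.} Let $0<t<\max\Phi$. By concavity,
$$J_1:=\{\Phi>t\}=(\alpha,V-\beta),\qquad J_2:=\{\Phi(V-\cdot)>t\}=(\beta,V-\alpha)$$
for some $\alpha,\beta>0$. Both intervals have length $\ell=V-\alpha-\beta$.
The set $J:=\{H>t\}$ coincides with $J_1\cup J_2$ on the left half of $[0,V]$, and with $J_1\cap J_2$ on the right half.
So $J$ is that one of $J_1$, $J_2$ which lies further to the left:
$$J=(\gamma,\gamma+\ell),\qquad\gamma=\min(\alpha,\beta).$$
For $0<\tau<1$ we have $\{k_s>\tau\}=(0,s/\tau)$. We write all six functions in (\ref{mergeIneq}) as integrals of the
indicators of their superlevel sets. It is then enough to prove, for $x=s_1/\tau$ and $y=s_2/\tau$, that
\begin{equation}
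\label{sets}
\abs{J_1\cap(0,a)\cap(0,x)}+\abs{J_2\cap(0,b)\cap(0,y)}\le\abs{J\cap(0,x+y)} .
\end{equation}
The right-hand side equals $\min\big(\ell,(x+y-\gamma)_+\big)$.

The reflection $\sigma\mapsto V-\sigma$ maps the second set on the left into $J_1\cap(V-b,V)$, which is disjoint from $(0,a)$.
Hence the left-hand side is at most $\abs{J_1}=\ell$.
Since $J_1$ and $J_2$ lie to the right of $\gamma$, it is also at most
$$(x-\gamma)_++(y-\gamma)_+\le(x+y-\gamma)_+ .$$
This gives (\ref{sets}).
\end{proof}

\section{The result in the plane}

In this section $\Omega\subset\Real^2$ is a bounded open set, and $\wa\in C^2(\Real^2)$ is a positive function with
subharmonic logarithm. The main case is $\wa\equiv1$. We put $d\mu=\wa\,dx$ and $V=\mu(\Omega)$, and we denote by $B$ the
centred disc of area $V$. Functions on $\Omega$ are rearranged with respect to $\mu$, and functions on $B$ with
respect to the Lebesgue measure.

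For $u\in\D(\Omega)$ set
$$f:=-\wa^{-1}\Delta u,\qquad\Phi(\sigma):=\int\limits_0^\sigma f^\dn(s)\,ds .$$
The function $\Phi$ is concave, and $\Phi(0)=\Phi(V)=0$. We define $H$ by (\ref{H}) and put
\begin{equation}
\label{diamond}
u^\diamond(x):=U(\pi\abs x^2),\qquad U(s):=\frac1{4\pi}\int\limits_s^V\frac{H(\sigma)}\sigma\,d\sigma,\qquad x\in B.
\end{equation}

We use the following isoperimetric inequality.

\begin{prop}
\label{iso}
{\rm\cite{BR}.} For every bounded set $E\subset\Real^2$ of finite perimeter,
$$\Big(\int_{\partial^*E}\sqrt\wa\,d\mathcal H^1\Big)^2\ge4\pi\mu(E).$$
\end{prop}

In \cite{BR} it is stated for Jordan domains. It extends to smooth sets by filling the holes and summing over
the components, and to general sets by approximation.

The next estimate is due to Talenti \cite{T81}. We include its short proof.

\begin{lm}
\label{twoDiscs}
Let $u\in\Wo_1^2(\Omega)$, $a=\mu\{u>0\}$, $b=\mu\{u<0\}$. Then
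$$
\begin{aligned}
(u_+)^\dn(s)&\le U_+(s):=\frac1{4\pi}\int_s^a\frac{\Phi(\sigma)}\sigma\,d\sigma,&&0<s<a,\\
(u_-)^\dn(s)&\le U_-(s):=\frac1{4\pi}\int_s^b\frac{\Phi(V-\sigma)}\sigma\,d\sigma,&&0<s<b.
\end{aligned}
$$
\end{lm}

\begin{proof}
Recall that in the plane $\Wo_1^2\subset\Wo_2^1\cap L_\infty$. Put $\nu(t)=\mu\{u>t\}$.
We multiply the equation $-\Delta u=\wa f$ by $\delta^{-1}\min\big((u-t)_+,\delta\big)$, integrate, and let $\delta\to0$.
For almost all $t\in(0,\sup u)$ this gives
$$-\frac d{dt}\int\limits_{u>t}\abs{\nabla u}^2\,dx=\int\limits_{u>t}f\,d\mu\le\Phi(\nu(t)).$$
The coarea formula and Proposition \ref{iso} give
$$-\frac d{dt}\int\limits_{u>t}\sqrt\wa\,\abs{\nabla u}\,dx\ge\sqrt{4\pi\nu(t)} .$$
By the Cauchy--Schwarz inequality, $4\pi\nu\le-\nu'\,\Phi(\nu)$. In other words, the non-decreasing function
$t\mapsto U_+(\nu(t))$ has derivative at least $1$ almost everywhere. Thus $t\le U_+(\nu(t))$, which is the first inequality.

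When $u$ is replaced by $-u$, the function $\Phi$ is replaced by $\Phi(V-\cdot)$. This gives the second inequality.
\end{proof}

We come to the main result of the paper.

\begin{thm}
\label{mainThm}
Let $u\in\D(\Omega)$. Then $u^\diamond$ is symmetric decreasing and belongs to $\D(B)$, the function $\abs{\Delta u^\diamond}$ is
equimeasurable with $\abs{\wa^{-1}\Delta u}$, and $u\prec u^\diamond$.
In particular, $v=u^\diamond$ satisfies $(\ref{toproveWeight})$, and for $\wa\equiv1$ it satisfies $(\ref{toprove})$.

If $\Delta u\in L_p(\Omega)$, $1<p<\infty$, then $u^\diamond\in\Wo_p^2(B)$.
\end{thm}

\begin{proof}
{\bf Step 1.} {\it Properties of $u^\diamond$.}

Since $H\ge0$, the function $u^\diamond$ is symmetric decreasing. The flux of $\nabla u^\diamond$ through the
centred circle which bounds area $s$ equals $4\pi sU'(s)=-H(s)$. It tends to zero as $s\to0$ and as $s\to V$.
Hence, after extension by zero,
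$$\Delta u^\diamond=-H'(\pi\abs x^2)\,\chi_B\qquad\text{in the sense of distributions in }\Real^2.$$
By part 1 of Lemma \ref{merge}, $\abs{\Delta u^\diamond}$ is equimeasurable with $\abs{\Phi'}=\abs{f^\dn}$, and so with $\abs f$.

Mollifying $u^\diamond(\lambda x)$, $\lambda>1$, we get functions from $C_0^\infty(B)$ which approximate $u^\diamond$ in $\D(B)$.
If $f\in L_p$, their Laplacians converge in $L_p$, and the Calder\'on--Zygmund inequality gives $u^\diamond\in\Wo_p^2(B)$.

\medskip
{\bf Step 2.} {\it The relation $u\prec u^\diamond$ holds for $u\in\Wo_1^2(\Omega)$.}

Let $0\le s_1\le a$, $0\le s_2\le b$. By Fubini's theorem, the three integrals in (\ref{mergeIneq}) are equal to
$4\pi\int_0^{s_1}U_+$, $4\pi\int_0^{s_2}U_-$ and $4\pi\int_0^{s_1+s_2}U$. Thus
\begin{equation}
\label{key}
\int\limits_0^{s_1}U_+\,ds+\int\limits_0^{s_2}U_-\,ds\le\int\limits_0^{s_1+s_2}U\,ds .
\end{equation}
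Given a measurable set $E\subset\Omega$, take $s_1=\mu(E\cap\{u>0\})$ and $s_2=\mu(E\cap\{u<0\})$.
By Lemma \ref{twoDiscs} and (\ref{key}), $\int_E\abs u\,d\mu\le\int_0^{\mu(E)}U$. This means that $u\prec u^\diamond$.

\medskip
{\bf Step 3.} {\it The relation $u\prec u^\diamond$ holds for $u\in\D(\Omega)$.}

Let $u_j\in C_0^\infty(\Omega)$ tend to $u$ in $\D(\Omega)$. Rearrangement does not increase distances in $L_1$.
So the corresponding functions $\Phi_j$ and $H_j$ converge uniformly, and $\abs{u_j}^\dn\to\abs u^\dn$ in $L_1$.
We pass to the limit in the inequality $4\pi\int_0^s\abs{u_j}^\dn\le\int_0^Vk_sH_j$ given by Step 2.
\end{proof}

\section{The cases of equality}

Here $n=2$ and $\wa\equiv1$. We need the theorem of Brothers and Ziemer.

\begin{prop}
\label{BZ}
{\rm\cite{BZ}.} Let $w\in W_2^1(\Real^2)$ be non-negative and compactly supported. Suppose that
$\nabla\overline w\ne0$ almost everywhere on $\{\overline w>0\}$ and that
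$\norm{\nabla w}_2=\norm{\nabla\overline w}_2$. Then $w$ is a translate of $\overline w$.
\end{prop}

\begin{thm}
\label{equality}
Let $u\in\Wo_1^2(\Omega)$, $u\not\equiv0$. Suppose that $\int_\Omega F(\abs u)=\int_BF(u^\diamond)$ for some strictly
increasing $F\in\mathfrak F$. Then $\Omega$ is a disc up to a null set, and $u$ or $-u$ is a translate of $\overline u$.
\end{thm}

\begin{proof}
Lemma \ref{twoDiscs} and (\ref{key}) give
$$\int\limits_\Omega F(\abs u)\,dx\le\int\limits_0^aF(U_+)\,ds+\int\limits_0^bF(U_-)\,ds\le\int\limits_BF(u^\diamond)\,dx .$$
Hence $(u_\pm)^\dn=U_\pm$. Changing the sign of $u$ if necessary, we assume $a>0$.
The concave function $\Phi$ is not identically zero, so it is positive on $(0,V)$. Further,
$$\int\abs{\nabla u_+}^2\,dx=\int fu_+\,dx\le\int\limits_0^\infty\Phi(\nu(t))\,dt
=\int\limits_0^a\frac{\Phi^2(s)}{4\pi s}\,ds=\int\abs{\nabla\overline{u_+}}^2\,dx .$$
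The opposite inequality follows from (\ref{PS}). By Proposition \ref{BZ}, $u_+$ is a translate of $\overline{u_+}$.
So $\{u>0\}$ is a disc $D_+$, and the singular part of $\Delta u_+$ is the uniform measure of mass $\Phi(a)$ on $\partial D_+$.

In the same way, either $u_-=0$ or the singular part of $\Delta u_-$ lies on the boundary of a disc disjoint from $D_+$.
The two circles have at most one common point. Since $\Delta u\in L_1$, we conclude that $\Phi(a)=0$.
Thus $a=V$, and the statement follows.
\end{proof}

\begin{cor}
\label{Rayleigh}
For $1<p<\infty$ and $1\le q\le\infty$ put
$$\Lambda_{p,q}(\Omega):=\min\Big\{\frac{\norm{\Delta u}_p}{\norm u_q}:\ u\in\Wo_p^2(\Omega),\ u\not\equiv0\Big\}.$$
Then $\Lambda_{p,q}(\Omega)\ge\Lambda_{p,q}(B)$ for every bounded open $\Omega\subset\Real^2$, where $\abs B=\abs\Omega$.
If $q<\infty$, equality holds only if $\Omega$ is a disc up to a null set, and every extremal in $B$ is symmetric
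decreasing up to sign.
\end{cor}

\begin{proof}
The minimum is attained by the compactness of the embedding $\Wo_p^2(\Omega)\to L_\infty(\Omega)$.
Apply Theorems \ref{mainThm} and \ref{equality} to an extremal.
\end{proof}

\begin{rem}
{\rm For $p=q=2$ this is Nadirashvili's theorem. For $q=\infty$ the constant is explicit. Indeed,
$4\pi U(0)=\int_0^VH'(\sigma)\big(\log\frac V\sigma-c\big)\,d\sigma$ for every $c\in\Real$. H\"older's inequality gives
$$\norm u_\infty\le\frac{\abs\Omega^{1/p'}}{4\pi}\,\min_{c\in\Real}\norm{\log s+c}_{L_{p'}(0,1)}\,\norm{\Delta u}_p,$$
and equality is attained in the disc. For $p=2$ the minimum equals $1$.}
\end{rem}

\begin{rem}
{\rm Let $g\in L_2(\Omega)$ be a load of arbitrary sign. Let $u\in\Wo_2^2(\Omega)$ and $w\in\Wo_2^2(B)$ solve
$\Delta^2u=g$ and $\Delta^2w=\overline g$. Then the plate $\Omega$ has the smaller compliance:
$$\int gu=2\int gu-\int\abs{\Delta u}^2\le2\int\overline g\,u^\diamond-\int\abs{\Delta u^\diamond}^2\le\int\overline g\,w .$$
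For related results on non-uniform loads see \cite{ABLL}.}
\end{rem}

\section{Sign changes of functions on a segment}

From now on all functions are defined on $[-1,1]$, and $\widetilde w(x):=w(-x)$.
For $m=1$ the relations (\ref{toproveSegm}) hold with $v=\overline u$, so we assume $m\ge2$.
The space $\Wo_p^m$ consists of the functions from $W_p^m(-1,1)$ which vanish at $\pm1$ together with their derivatives
of order less than $m$. An integrable function is the $m$-th derivative of a function from $\Wo_1^m$ if and only if it is
orthogonal to the polynomials of degree less than $m$.

An {\it $N$-alternation} of a function $f$ is a family of sets $A_0,\dots,A_N$ of positive measure, each lying to the
left of the next one, on which $f$ takes the two strict signs in turn. The {\it sign} of the alternation is the sign of $f$
on $A_N$. We denote by $S(f)$ the supremum of such $N$.

Let $w$ be absolutely continuous, and choose points $x_i\in A_i$ of an $N$-alternation of $w$.
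On $(x_{i-1},x_i)$ the derivative $w'$ has the sign of $w(x_i)$ on a set of positive measure. Hence $S(w')\ge S(w)-1$.
If $w(\pm1)=0$, we can also use the intervals $(-1,x_0)$ and $(x_N,1)$, and we get an $(N+1)$-alternation of $w'$ of the
opposite sign. Iteration gives the following form of Rolle's theorem.

\medskip
\noindent
$(R)$ If $w\in\Wo_1^m$ has an $N$-alternation of sign $\eps$, then $w^{(m)}$ has an $(N+m)$-alternation of sign $(-1)^m\eps$.

\begin{prop}
\label{HR}
{\rm\cite{HR}.} For any $k$ integrable functions on an interval there is a step function with values $\pm1$ and at
most $k$ jumps which is orthogonal to all of them.
\end{prop}

The first part of the next lemma is a version of the classical extremal property of perfect splines.
It provides a substitute for $\abs u$.

\begin{lm}
\label{modulus}
{\bf 1.} For every $u\in\Wo_1^m$ there is $\hat u\in\Wo_1^m$ such that $\abs{\hat u^{(m)}}=\abs{u^{(m)}}$ and $\hat u\ge\abs u$.

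{\bf 2.} For every odd $u\in\Wo_1^m$ there is an odd $\check u\in\Wo_1^m$ such that $\abs{\check u^{(m)}}=\abs{u^{(m)}}$, and
$\check u\ge\abs u$ on $(0,1)$.
\end{lm}

\begin{proof}
{\bf 1.} By Proposition \ref{HR} there is a step function $\sigma=\pm1$ with at most $m$ jumps such that $\sigma\abs{u^{(m)}}$
is orthogonal to the polynomials of degree less than $m$. We may assume that $\sigma=(-1)^m$ near $x=1$.
Define $\hat u\in\Wo_1^m$ by $\hat u^{(m)}=\sigma\abs{u^{(m)}}$.

Let $w=\hat u\pm u$. Then $\sigma w^{(m)}\ge0$, so every alternation of $w^{(m)}$ is an alternation of $\sigma$.
If $w$ were negative somewhere, then by $(R)$ the function $\sigma$ would have an $m$-alternation of sign $-(-1)^m$.
This requires at least $m+1$ jumps. Hence $w\ge0$.

{\bf 2.} Now $\abs{u^{(m)}}$ is even. We apply Proposition \ref{HR} on $(0,1)$ to the $\lceil m/2\rceil$ functions
$x^j\abs{u^{(m)}}$, where $j=m-1,m-3,\dots$ and $j\ge0$. We extend $\sigma$ by $\sigma(-x)=(-1)^{m+1}\sigma(x)$.
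Then $\sigma$ has at most $m+1$ jumps in $(-1,1)$, and $\sigma\abs{u^{(m)}}$ is orthogonal to all polynomials of degree less than $m$.
Again we take $\sigma=(-1)^m$ near $x=1$, and we define $\check u$ by $\check u^{(m)}=\sigma\abs{u^{(m)}}$. This function is odd.

If the odd function $w=\check u\pm u$ were negative at a point of $(0,1)$, it would have a $1$-alternation of negative sign.
By $(R)$, the function $\sigma$ would have an $(m+1)$-alternation of sign $-(-1)^m$, and so at least $m+2$ jumps.
\end{proof}

\begin{cor}
\label{polarization}
Let $u=u_e+u_o$ be the decomposition of $u\in\Wo_1^m$ into its even and odd parts, and let $u^\#:=u_e+\check u_o$.
Then $\abs{(u^\#)^{(m)}}$ is equimeasurable with $\abs{u^{(m)}}$, and $u\prec u^\#$.
\end{cor}

\begin{proof}
The values of $\abs{u^{(m)}}$ at $x$ and $-x$ are $\abs{u_e^{(m)}(x)\pm u_o^{(m)}(x)}$.
This unordered pair depends on $u_o^{(m)}(x)$ only through its modulus, which gives the first claim.
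For $F\in\mathfrak F$ the function $t\mapsto F(\abs{c+t})+F(\abs{c-t})$ is even and convex, hence non-decreasing in $\abs t$.
Taking $c=u_e(x)$, we get the second claim.
\end{proof}

Let $1<p<\infty$. We call $L\in C^1(\Real)$ a {\it regular integrand of order $p$} if it is even and strictly convex, and
$c\abs\xi^p\le L(\xi)\le C\abs\xi^p$ for some $c,C>0$. Then $L'$ is an odd increasing homeomorphism of $\Real$.

\begin{lm}
\label{load}
Let $L$ be a regular integrand of order $p$, and let $h\ne0$ be a finite non-negative measure on $(-1,1)$.
Let $u$ minimize $\int L(w^{(m)})\,dx-\int w\,dh$ over $w\in\Wo_p^m$.

{\bf 1.} The function $u$ is non-negative. It first does not decrease and then does not increase.

{\bf 2.} If $h\ge\widetilde h$ on $(0,1)$ and $\int u'\,dh=0$, then $u$ is even.
\end{lm}

\begin{proof}
Put $y=L'(u^{(m)})$. The Euler equation is $(-1)^my^{(m)}=h$.
Thus $y^{(m-1)}$ is bounded and monotone, $y$ is Lipschitz, and $u\not\equiv0$.

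{\bf 1.} We have $S(y^{(m-1)})\le1$, whence $S(u^{(m)})=S(y)\le m$.
Applying $(R)$ to $u'\in\Wo_1^{m-1}$, we get $S(u')\le1$. So one of the functions $\pm u$ has the stated shape.
It is $u$, because $\int u\,dh=\int yu^{(m)}\,dx>0$. Note also that $S(y)\ge m$ by $(R)$, and therefore $S(y)=m$.

{\bf 2.} Let $\psi$ be the inverse of $L'$, and let $\Psi$ be a primitive of $\psi$.
The function $\Psi$ is even and strictly increasing on $[0,\infty)$. Integrating by parts $m-1$ times, we obtain
$$0=\int u'\,dh=-\int\limits_{-1}^1u^{(m)}y'\,dx=-\int\limits_{-1}^1\psi(y)y'\,dx=\Psi(y(-1))-\Psi(y(1)).$$
Hence $\abs{y(1)}=\abs{y(-1)}$. Since $S(y)=m$, it follows that $y(1)=(-1)^my(-1)$.

Put $w=u-\widetilde u$ and $z=y-(-1)^m\widetilde y$. Then $z(\pm1)=0$, and
$$w^{(m)}=\psi(y)-\psi\big((-1)^m\widetilde y\big)$$
has the same sign as $z$ at every point. Suppose that $w\not\equiv0$. As $w$ is odd, $S(w)\ge1$.
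By $(R)$ we have $S(z)\ge m+1$. Since $z(\pm1)=0$, this gives $S(z')\ge m+2$, and consequently $S(z^{(m-1)})\ge4$.

On the other hand, the measure $(-1)^mz^{(m)}=h-\widetilde h$ is non-positive on $(-1,0]$ and non-negative on $[0,1)$.
So $(-1)^mz^{(m-1)}$ first does not increase and then does not decrease, and $S(z^{(m-1)})\le2$.
This contradiction shows that $w\equiv0$.
\end{proof}

\section{The result for derivatives of arbitrary order}

We call a bounded, positive, symmetric decreasing function $g$ on $(-1,1)$ a {\it profile}.
In this section $\norm w$ denotes either $\int g\overline w\,dx$ for a profile $g$, or $\norm w_q$ with $1\le q<\infty$.
On continuous functions both norms have the following properties.

\medskip
\noindent
$(N1)$ If $w_1\prec w_2$, then $\norm{w_1}\le\norm{w_2}$.

\medskip
\noindent
$(N2)$ If $\abs{w_1}\le w_2$ and $\norm{w_1}=\norm{w_2}$, then $\abs{w_1}=w_2$.

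\medskip
\noindent
$(N3)$ If $w\ge0$ and $w\not\equiv0$, then there is a bounded non-decreasing function $\gamma\ge0$ on the range of $w$ such that
$\int\gamma(w)\phi\,dx\le\norm\phi$ for all $\phi$, with equality for $\phi=w$.

\medskip
Only $(N3)$ needs a comment. For the $L_q$-norm take $\gamma(t)=(t/\norm w_q)^{q-1}$.
For the other norm let $\gamma(t)$ be the mean value of $g$ over the set $\{x\ge0:\overline w(x)=t\}$, which is a point or
an interval. Then $\gamma(w)\prec g$ and $\int\gamma(w)w=\int g\overline w$, and the Hardy--Littlewood inequality gives the rest.

\begin{lm}
\label{minimizers}
Let $L$ be a regular integrand of order $p$. The functional
$$I(w)=\int\limits_{-1}^1L(w^{(m)})\,dx-\norm w$$
attains its minimum on $\Wo_p^m$. Every minimizer is symmetric decreasing up to sign.
\end{lm}

\begin{proof}
A minimizer exists, since $I$ is coercive and the embedding $\Wo_p^m\to C[-1,1]$ is compact.
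The minimum is negative, so zero is not a minimizer.

{\bf 1.} Let $u\ge0$ be a minimizer, and put $h=\gamma(u)\,dx$, with $\gamma$ taken from $(N3)$.
Then $\int L(w^{(m)})\,dx-\int w\,dh\ge I(w)$, with equality for $w=u$.
Hence Lemma \ref{load} applies to $u$. In particular, $\{u>0\}$ is an interval.

Suppose in addition that $u\ge\widetilde u$ on $(0,1)$. Then $h\ge\widetilde h$ on $(0,1)$.
Moreover, $\int u'\,dh=\int\gamma(u)u'\,dx=0$ because $u(\pm1)=0$.
By Lemma \ref{load}, $u$ is even and hence symmetric decreasing.

{\bf 2.} Let $u$ be any minimizer. By Lemma \ref{modulus} and $(N1)$, the function $\hat u$ is a minimizer with the same norm.
By $(N2)$, $\abs u=\hat u$. Part 1 shows that $\{u\ne0\}$ is an interval. So no minimizer changes sign.

{\bf 3.} Let $u\ge0$ be a minimizer. By Corollary \ref{polarization}, $u^\#$ is a minimizer too.
It does not change sign and has the same even part as $u$, so $u^\#\ge0$. Its odd part $\check u_o$ is non-negative on $(0,1)$.
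By part 1, $u^\#$ is symmetric decreasing. Thus $\check u_o=0$. Since $\abs{u_o}\le\abs{\check u_o}$, we get $u=u^\#$.
\end{proof}

\begin{thm}
\label{segmThm}
For every $u\in\Wo_1^m$ there is a symmetric decreasing function $v\in\Wo_1^m$ such that $v^{(m)}\prec u^{(m)}$ and $u\prec v$.
\end{thm}

\begin{proof}
{\bf Step 1.} {\it The statement holds for $u\in\Wo_2^m$.}

Let $\mathcal K$ be the closed convex cone of symmetric decreasing functions in $\Wo_2^m$.
For a regular integrand $L$ of order $2$ and a profile $g$ we put
$$J_{L,g}(v):=\int\limits_{-1}^1\big(L(v^{(m)})-L(u^{(m)})\big)\,dx+\int\limits_{-1}^1g\,(\overline u-v)\,dx,\qquad v\in\mathcal K .$$
This functional is convex, continuous and coercive. Lemma \ref{minimizers} shows that $\min_{\mathcal K}J_{L,g}\le0$.
Note also that a convex combination of functionals of this form is again of this form.

Take finitely many such functionals $J_1,\dots,J_N$ and $\eps>0$. We claim that there is $v\in\mathcal K$ with $J_i(v)<\eps$ for all $i$.
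Otherwise the convex set
$$\{\xi\in\Real^N:\ \text{there is }v\in\mathcal K\text{ with }\xi_i\ge J_i(v)\text{ for all }i\}$$
can be separated from the open set $\{\xi:\ \xi_i<\eps\text{ for all }i\}$.
This produces a convex combination of the $J_i$ which is at least $\eps$ on $\mathcal K$, a contradiction.

Thus the weakly compact sets $\{v\in\mathcal K:J_{L,g}(v)\le\eps\}$ have the finite intersection property.
So there is one $v\in\mathcal K$ with $J_{L,g}(v)\le0$ for all $L$ and $g$.
We multiply first $g$ and then $L$ by a positive factor tending to zero, and obtain
$$\int L(v^{(m)})\,dx\le\int L(u^{(m)})\,dx,\qquad\int g\overline u\,dx\le\int gv\,dx .$$
In the first inequality we let $L$ tend to $(\abs\xi-t)_+$, $t>0$. For this we mollify the latter function and add a small multiple of $\xi^2$.
In the second we let $g$ tend to $\chi_{(-r,r)}$. This gives (\ref{toproveSegm}).

\medskip
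{\bf Step 2.} {\it The statement holds for $u\in\Wo_1^m$.}

Let $u_j\in C_0^\infty(-1,1)$ tend to $u$ in $W_1^m$, and let $v_j$ be given by Step 1. Then
$$\int\big(\abs{v_j^{(m)}}-t\big)_+\,dx\le\int\big(\abs{u_j^{(m)}}-t\big)_+\,dx,\qquad t>0,$$
so the functions $v_j^{(m)}$ are uniformly integrable. Along a subsequence they converge weakly in $L_1$ to $v^{(m)}$ for some
$v\in\Wo_1^m$, and $v_j\to v$ uniformly. Hence $v$ is symmetric decreasing and $u\prec v$.
The relation $v^{(m)}\prec u^{(m)}$ follows from the weak lower semicontinuity of convex integrals.
\end{proof}

\section{Appendix. Extremals in one-dimensional embeddings}

By Theorem \ref{segmThm}, the sharp constant in the inequality
\begin{equation}
\label{embedding}
\norm u_q\le C\,\Vert u^{(m)}\Vert_p,\qquad u\in\Wo_p^m(-1,1),
\end{equation}
can be computed on symmetric decreasing functions for all $p,q\in[1,\infty]$.
The same is true for any pair of rearrangement invariant norms. For $1<p<\infty$ there are no other extremals.

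\begin{thm}
\label{extremals}
Let $m\ge2$, $1<p<\infty$ and $1\le q\le\infty$. Then every extremal function in $(\ref{embedding})$ is symmetric decreasing up to sign.
\end{thm}

\begin{proof}
Let $u$ be an extremal. After multiplication by a positive constant it minimizes $\Vert w^{(m)}\Vert_p^p-\norm w_q$.
For $q<\infty$ the statement follows from Lemma \ref{minimizers}.

Let $q=\infty$. After a change of sign and a reflection, $\norm u_\infty=u(x_0)$ for some $x_0\in[0,1)$.
Then $u$ minimizes $\Vert w^{(m)}\Vert_p^p-w(x_0)$, and $u'(x_0)=0$.
It remains to apply Lemma \ref{load} with $h$ equal to the unit mass at $x_0$.
\end{proof}

By duality, Theorem \ref{segmThm} also gives an inequality for functions without boundary conditions.
Let $E_p(f)$ be the distance in $L_p(-1,1)$ from $f$ to the polynomials of degree less than $m$.

\begin{cor}
Let $f,f_0\in W_1^m(-1,1)$, and let $f_0^{(m)}$ be the symmetrization of $f^{(m)}$. Then $E_p(f)\le E_p(f_0)$ for all $1\le p\le\infty$.
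\end{cor}

\begin{proof}
Duality and integration by parts give
$$E_p(f)=\sup\Big\{\int f^{(m)}u\,dx:\ u\in\Wo_1^m,\ \Vert u^{(m)}\Vert_{p'}\le1\Big\}.$$
For such $u$ take $v$ from Theorem \ref{segmThm}. Then $\Vert v^{(m)}\Vert_{p'}\le1$, and
$$\int f^{(m)}u\,dx\le\int f_0^{(m)}\,\overline u\,dx\le\int f_0^{(m)}v\,dx\le E_p(f_0).\qedhere$$
\end{proof}

\end{document}
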